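\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\tX}{\widetilde X}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Cl}{Cl}

\title{Manin's conjecture for split 9--nodal cubic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Suppose that $X$ is a nodal cubic threefold over $\Q$ with a projective small
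resolution of Picard number $\rho$. Manin's conjecture \cite{FMT}, as refined by
Peyre \cite{P}, predicts that, once accumulating subsets are removed, the number
of rational points of height at most $B$ is asymptotic to
$cB^2(\log B)^{\rho-1}$ for an explicit constant $c$. For the Segre cubic, which
has ten nodes, Vaughan and Wooley \cite{VW} found the order of magnitude and
de la Bret\`eche \cite{dlB} proved the asymptotic formula. Certain cubic
fourfolds with non--isolated singularities have been treated by Blomer,
Br\"udern and Salberger \cite{BBS} and, recently, by Browning, Munshi and Wang
\cite{BMW}. As far as we know, however, the Segre cubic is the only nodal cubic
threefold for which the conjecture has been established.

We prove it here for every 9--nodal cubic threefold over $\Q$ that is
\emph{split}, in the sense that its nine planes are defined over $\Q$. That is
(Theorem \ref{manin} below), the number of rational points of height at most $B$
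outside the planes is asymptotic to
\[
\tfrac1{16}\,\tau\,B^2(\log B)^4,
\]
where $\tau$ is Peyre's Tamagawa number. Real and congruence conditions can be
imposed (Theorem \ref{main}), so the points are also equidistributed. Unlike the
Segre cubic these threefolds have a modulus, and their automorphism groups are
finite, so that results on equivariant compactifications do not apply to them.
We do not treat the non--split forms.

The count takes place on the universal torsor, a cubic hypersurface in the space
of $3\times3$ matrices. Vaughan and Wooley used these variables for the Segre
cubic, and Shepherd-Barron \cite{SB} described the torsor in the 9--nodal case.
Its equation is linear in each of three blocks of three variables, and we count
lattice points in whichever block is largest. This is only just enough, since
when the blocks have the same size a typical lattice contributes a bounded
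number of points. Nevertheless it gives an upper bound of the right order in
every box, because one system of coprimality conditions suits all three blocks
at once. That bound, applied at a smaller height, shows that few of the lattices
are skew, and the asymptotic formula follows.

\section{The torsor and its integral points}

Indices are read modulo $3$. Fix non--zero integers $a_i,b_j$ with
$a_1a_2a_3\ne b_1b_2b_3$, and let $X\subset\PP^5$ be given by
\begin{equation}\label{eqX}
F:=x_1x_2x_3-y_1y_2y_3=0,\qquad \ell:=\sum a_ix_i-\sum b_jy_j=0 .
\end{equation}
Let $L_{ij}\subset X$ be the plane $x_i=y_j=0$, and let $C\subset\Gm^6$ be the
cone over $X-\bigcup L_{ij}$. We write $w=(x,y)$. Implied constants may depend
on the $a_i$ and $b_j$.

\begin{lemma}
The threefolds \eqref{eqX} are exactly the split 9--nodal cubic threefolds
over $\Q$.
\end{lemma}
\begin{proof}
By \cite[\S3]{SB}, a 9--nodal cubic threefold contains nine planes $L_{ij}$,
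each row and each column of the array $(L_{ij})$ is a hyperplane section, say
$x_i=0$ and $y_j=0$, and the equation of the threefold is a linear combination of
$\prod x_i$ and $\prod y_j$. If the planes are rational then these linear forms
can be taken over $\Q$, and after rescaling we have a hyperplane section of $F=0$.

If $a_1=0$, say, then $(1,0,\dots,0)$ is a singular point of the section and is
not a node. If no coefficient vanishes, then the section has a node on each of
the nine singular lines of $F=0$. Any further singular point has all the
$a_ix_i$ and $b_jy_j$ equal, and there is such a point just when
$\prod a_i=\prod b_j$.
\end{proof}

As in \cite[\S2]{SB}, define $\pi:\A^9\to\A^6$ by $x_i=\prod_jz_{ij}$ and
$y_j=\prod_iz_{ij}$, and put $\Phi=\ell\circ\pi$. The kernel $S$ of $\pi$ on
$\Gm^9$ is a split torus, and
\begin{equation}\label{split}
(\pi,z_{11},z_{12},z_{21},z_{22}):\ \Gm^9\longrightarrow
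\{w\in\Gm^6:F(w)=0\}\times\Gm^4
\end{equation}
is an isomorphism. Put
\[
u_i=z_{ii},\qquad r_i=z_{i+1,i+2},\qquad s_i=z_{i+2,i+1}.
\]
Then $x_i=u_ir_{i+2}s_{i+1}$ and $y_i=u_ir_{i+1}s_{i+2}$, so that
\[
\Phi=c_1u_1+c_2u_2+c_3u_3,\qquad c_i=a_ir_{i+2}s_{i+1}-b_ir_{i+1}s_{i+2}.
\]

\begin{definition}
The \emph{even transversals} of $z$ are the vectors $u,r,s$, and the
\emph{odd transversals} are the triples $\{u_i,r_i,s_i\}$. An \emph{odd pair}
consists of two entries of one odd transversal.
\end{definition}

Exactly one diagonal of each $2\times2$ minor is an odd pair. A cyclic permutation
of the columns of $z$, and of the $b_j$, permutes the even transversals
cyclically and takes odd pairs to odd pairs. Put
$\Delta=(\prod a_i-\prod b_j)\prod a_i\prod b_j$.

\begin{lemma}\label{omega}
There are compact open sets $\Omega_p\subset\Z_p^9$, one for each prime $p$,
with these properties.
\begin{enumerate}
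\item[(1)] If $z\in\Omega_p$, then $\pi(z)$ is primitive and every odd pair has a
member of valuation at most $v_p(\Delta)$.
\item[(2)] If $w\in C(\Q_p)$ is a primitive vector of $\Z_p^6$, then
$\pi^{-1}(w)\cap\Omega_p$ is a single $S(\Z_p)$--orbit.
\item[(3)] If $p\nmid\Delta$, then $z\in\Omega_p$ if and only if no odd pair and
no even transversal vanishes modulo $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $k=v_p(\Delta)$ and take $w$ as in (2). Via $e=v_p(z)$, the
$S(\Z_p)$--orbits in $\pi^{-1}(w)\cap\Z_p^9$ correspond to the matrices $e$ of
non--negative integers with row sums $v_p(x_i)$ and column sums $v_p(y_j)$. Such
matrices exist, because the two totals agree.

One coordinate of $w$ is a unit, and $\ell(w)=0$ forces a second to have valuation
at most $k$. Choose two such coordinates. They correspond to two lines (rows or
columns) of $e$. Choose the entries of $e$ along these lines: zeros on the first,
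and on the second entries with the right sum, none exceeding the sum prescribed
for the line that crosses it there. All these choices can be made to depend only
on $w$ modulo $p^{k+1}$.

If the two lines are parallel, then $e$ is now determined. Otherwise there
remains a $2\times2$ minor with prescribed row and column sums. It is determined
up to adding an integer along one diagonal and subtracting it along the other,
and there is a unique choice for which its odd pair contains a zero.

Let $\Omega_p$ consist of those $z$ for which $\pi(z)$ lies in one of these
residue classes and $v_p(z)$ obeys the choices made for that class. This is a
condition modulo $p^{k+1}$, and (2) holds. So does (1), since an odd pair either
meets one of the two lines or is the odd pair of the remaining minor.

If $k=0$, then any $z$ above $w$ with the properties in (1) obeys the choices,
so we can enlarge $\Omega_p$ to contain every $z$ with those properties. If no odd
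pair vanishes modulo $p$, then at most three entries do. In that case
$\pi(z)\equiv0$ just when the vanishing entries meet every row and column, that
is, when they form an even transversal. This gives (3).
\end{proof}

Put $\Omega=\Z^9\cap\prod\Omega_p$. By (2), every primitive integral point of $C$
has exactly $\#S(\Z)=16$ preimages in $\Omega$.

Call $(r,s)\in\Z^6$ \emph{admissible} if $r$ and $s$ are primitive and
$\gcd(r_i,s_i)$ divides $\Delta$ for each $i$, and define admissibility in
$\Z_p^6$ in the same way. Each coordinate of $\pi(z)$ is divisible by an entry of
each even transversal. So if $z\in\Omega$, then $u$ is primitive and $(r,s)$ is
admissible.

\begin{lemma}\label{coeff}
\begin{enumerate}
\item[(1)] The vector $c$ does not vanish at any admissible point of $\Z_p^6$. For
admissible $(r,s)\in\Z^6$, the integer $g=\gcd(c_1,c_2,c_3)$ is $O(1)$ and its
prime factors divide $\Delta$.
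\item[(2)] If $(r,s)$ is admissible, $p\nmid\Delta$ and $p\mid r_is_i$, then
$p\nmid\gcd(c_{i+1},c_{i+2})$.
\item[(3)] If $z\in(\R^*)^9$, then $|c_iu_i|\gg|x_i|$ for some $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Work over a field in which $\Delta\ne0$, and suppose that $c=0$ while no
pair $(r_i,s_i)$ vanishes. The points $\xi_i=r_i/s_i$ of $\PP^1$ satisfy
$\xi_{i+2}=(b_i/a_i)\xi_{i+1}$. As $\prod(b_i/a_i)\ne1$, they are all $0$ or all
$\infty$, so $r=0$ or $s=0$. Taking the field to be $\F_p$ shows that $p\nmid g$
if $p\nmid\Delta$. Taking it to be $\Q_p$ shows that $c$ has no zero on the
compact set of admissible points, so that $v_p(g)$ is bounded.

(2) Say $i=1$ and $p\mid r_1$. Then $p\nmid s_1$ and
$(c_2,c_3)\equiv s_1(-b_2r_3,a_3r_2)\not\equiv0$. The case $p\mid s_1$ is similar.

(3) We have $c_iu_i=a_ix_i-b_iy_i$. The three ratios $b_iy_i/a_ix_i$ have a fixed
product different from $1$, so one of them is bounded away from $1$.
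\end{proof}

We compare measures on $C$ and on the torsor, as Salberger \cite{Sa} does in
general. Let $\omega=dx\,dy/(dF\,d\ell)$ and $\omega'=dz/d\Phi$ be the Leray forms
on $C$ and on the smooth part of $\Phi=0$. For a place $v$ and
$G_v\subset\Q_v^6$, put
\[
\sigma_v(G_v)=\int_{C(\Q_v)\cap G_v}|\omega|_v .
\]
We write simply $\sigma_p$ when $G_p$ is the set of all primitive vectors.

\begin{lemma}\label{measure}
\begin{enumerate}
\item[(1)] On $\pi^{-1}(C)$ we have
$\omega'=\pm\pi^*\omega\wedge\bigwedge_{i,j\le2}dz_{ij}/z_{ij}$.
\item[(2)] If $G_p$ is a compact open set of primitive vectors, then the zeros of
$\Phi$ in $\Omega_p\cap\pi^{-1}(G_p)$ have $|\omega'|_p$--measure
$(1-1/p)^4\sigma_p(G_p)$.
\item[(3)] If $p\nmid\Delta$, then
$(1-1/p)^4\sigma_p=(1-1/p)^5(1+5/p+5/p^2+1/p^3)=1+O(p^{-2})$.
\end{enumerate}
\end{lemma}
\begin{proof}
The form $dx\,dy/dF$ is $x_1x_2x_3$ times the standard invariant form on the torus
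$F=0$, and $dz$ is $\prod z_{ij}=x_1x_2x_3$ times the standard invariant form on
$\Gm^9$. So (1) follows from \eqref{split}. Then (2) follows from Lemma
\ref{omega}(2), as the coordinate hyperplanes meet $\Phi=0$ in a null set.

For (3), $\Phi$ has no critical point on the reduction of $\Omega_p$, so we need
only count its zeros there and divide by $p^8$. Sort the points
$(\xi_i)\in\PP^1(\F_p)^3$ according as $0,1,2$ or $3$ of the $\xi_i$ lie in
$\{0,\infty\}$. The number of zeros is
\[
(p-1)^4\big\{(p-1)^3(p+1)+6(p-1)^2p+6(p-1)(2p-1)+6(p-1)\big\},
\]
which equals $(p-1)^5(p^3+5p^2+5p+1)$.
\end{proof}

\section{An upper bound}

For a matrix $Z$ of positive reals, let $U_i,R_i,S_i$ be the entries in the
positions of $u_i,r_i,s_i$, and put
\[
U=U_1U_2U_3,\qquad V=\prod_iR_iS_i,\qquad
|u|_Z=\Big(\sum u_i^2/U_i^2\Big)^{1/2}.
\]
The first lemma is standard; compare Heath-Brown \cite[Lemma 3]{HB}.

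\begin{lemma}\label{lattice}
Suppose that $0\ne c\in\Z^3$, and put $g=\gcd(c_i)$ and $\mu=\max|c_i|U_i$. Let
$\lambda_1\le\lambda_2$ be the successive minima of
$\Lambda=\{u\in\Z^3:c\cdot u=0\}$ for $|\cdot|_Z$.
\begin{enumerate}
\item[(1)] $\lambda_1\lambda_2\asymp\mu/gU$.
\item[(2)] $\Lambda$ has $O(A/\lambda_1+A^2/\lambda_1\lambda_2)$ non--zero
vectors with $|u|_Z\le A$.
\item[(3)] Of these, $O(1+A^2gU/\mu)$ are primitive.
\end{enumerate}
\end{lemma}
\begin{proof}
A basis of $\Lambda$ has vector product $\pm c/g$. After dividing the coordinates
by the $U_i$, the vector product becomes $\pm(c_iU_i)/gU$, and Minkowski's
theorem gives (1). A reduced basis gives (2). If $\lambda_2>A$, then at most two
of the vectors are primitive; otherwise (3) follows from (2).
\end{proof}

Call a point of $C$ \emph{special} if $a_ix_i=b_jy_j$ for some $i,j$.

\begin{lemma}\label{special}
There are $O(B^2\log B)$ special integral points with $\max|w_i|\le B$,
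for $B\ge2$.
\end{lemma}
\begin{proof}
If $a_1x_1=b_1y_1$, then $b_1x_2x_3=a_1y_2y_3$ and
$a_2x_2+a_3x_3=b_2y_2+b_3y_3$. These equations define a conic, which is smooth
because $\prod a_i\ne\prod b_j$. It has $O(B)$ rational points of height at
most $B$, so there are $O(B\log B)$ possibilities for $(x_2,x_3,y_2,y_3)$. There
are $O(B)$ for $(x_1,y_1)$.
\end{proof}

\begin{proposition}\label{box}
Suppose that all $Z_{ij}\ge1$, and let $M$ and $m$ be the greatest and the least
of the six row and column products of $Z$. The number of $z\in\Omega$ such that
$Z_{ij}\le|z_{ij}|<2Z_{ij}$, $\Phi(z)=0$ and $\pi(z)$ is not special is
$O\big(M^2(m/M)^{1/2}\big)$.
\end{proposition}
\begin{proof}
We use only property (1) of Lemma \ref{omega}, which is unaffected by cyclic
permutation of the columns. So we can assume that $U$ is the greatest of the
products along the even transversals. Since $UV\le M^2m$, this gives
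$V\le(M^2m)^{2/3}$. By Lemmas \ref{coeff}(1) and \ref{lattice}(3), the number in
question is
\begin{equation}\label{twoterms}
\ll V+U\sum_{r,s}\mu^{-1},
\end{equation}
where the sum is over the admissible $(r,s)$ in the box with $c_1c_2c_3\ne0$.
By Lemma \ref{coeff}(3), $m\ll\mu\ll M$.

We claim that $\mu\le\theta M$ for only $O(\theta V)$ of these $(r,s)$. We can
suppose that $\theta$ is small and that $M$ is the product along the first row or
the first column. Put $D=M/U_1=\max(R_3S_2,R_2S_3)$. If $\mu\le\theta M$, then
\[
0<|a_1r_3s_2-b_1r_2s_3|\le\theta D .
\]
As $\theta$ is small, this forces $R_3S_2\asymp R_2S_3\asymp D$. Fix one of the
$O(\theta D)$ possible values of $c_1$. If $R_2\ge R_3$, fix also $r_3$ and $s_3$.
Since $\gcd(r_3,s_3)\mid\Delta$, the integer $r_2$ is then determined to a modulus
$\gg R_3$, and it determines $s_2$. So this value of $c_1$ is taken by
$O(R_3S_3\cdot R_2/R_3)=O(D)$ quadruples. If $R_2<R_3$, the same holds on fixing
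$r_2$ and $s_2$ instead. In all there are $O(\theta D^2)=O(\theta R_2R_3S_2S_3)$
quadruples, and the claim follows.

Summing over dyadic ranges of $\mu$ now gives
$\sum\mu^{-1}\ll VM^{-1}\log(2M/m)$. So \eqref{twoterms} is
$O\big(M^2(m/M)^{2/3}+Mm\log(2M/m)\big)$, which is enough.
\end{proof}

\begin{corollary}\label{upper}
Suppose that $B\ge2$ and $0<\epsilon\le1$.
\begin{enumerate}
\item[(1)] The number of primitive integral points of $C$ with $\max|w_i|\le B$
and $\min|w_i|\le\epsilon B$ is $O\big(\epsilon^{1/3}B^2(\log B)^4+B^2\log B\big)$.
\item[(2)] The number of all integral points of $C$ with $\max|w_i|\le B$ is
$O\big(B^2(\log B)^4\big)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Lemma \ref{special} deals with the special points. Lift the others to $\Omega$ and
take the $Z_{ij}$ to be powers of $2$. If $M\asymp2^{-j}B$ and $m=2^{-k}M$, there
are $O((k+1)^6)$ possibilities for the row and column products, and
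$O((\log B)^4)$ matrices $Z$ for each. Each box contributes
$O(B^24^{-j}2^{-k/2})$. Summing over $j,k\ge0$ with $2^{-j-k}\ll\epsilon$ gives
(1). For (2), take $\epsilon=1$ and sum over the greatest common divisor of the
coordinates.
\end{proof}

\section{Boxes with a large transversal}

From now on fix, for each $p$, a compact open set $G_p$ of primitive vectors in
$\Z_p^6$, equal to the set of all of them for almost all $p$. Put
\[
\Omega'_p=\Omega_p\cap\pi^{-1}(G_p),\qquad \Omega'=\Z^9\cap\prod\Omega'_p,\qquad
\mathfrak S=\prod_p(1-1/p)^4\sigma_p(G_p).
\]
Fix also a continuous function $f\ge0$ of compact support on $(\R^*)^9$, and put
\[
N(Z)=\sum_{z\in\Omega',\ \Phi(z)=0}f(z/Z),
\]
where the division is entry by entry.

In this section $Z_{ij}=B^{t_{ij}}$, where $B\to\infty$ and $t$ is a fixed matrix
with positive entries whose rows and columns all have sum $1$. Implied constants
may depend on $f$, $t$ and the $G_p$. We assume that the sum of $t$ along some even
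transversal exceeds $1$. After a cyclic permutation of the columns, which
preserves (1) and (3) of Lemma \ref{omega}, this transversal is the diagonal.
So there is $\delta>0$ such that
\[
Z_{ij}\ge B^\delta,\qquad U\ge B^{1+\delta},\qquad UV=B^3 .
\]
Let $\mathcal A$ be the set of admissible $(r,s)$ for which $(r/R,s/S)$ lies in
the projection of the support of $f$. It has $O(V)$ elements. For each of them
$\mu\asymp B$ and $g\ll1$, by Lemma \ref{coeff}, so that
\begin{equation}\label{covol}
\lambda_1\lambda_2\asymp B/U .
\end{equation}
Put $\eta=\delta/4$, and call $(r,s)\in\mathcal A$ \emph{skew} if
$\lambda_2>B^{-\eta}$.

\begin{lemma}\label{skew}
The number of skew pairs is $o(V)$.
\end{lemma}
\begin{proof}
First discard the pairs with $|c_i|\le B^{1-\eta}/U_i$ for some $i$. Given the other
variables, this inequality confines $r_{i+2}$ to an interval of length
$O(B^{-\eta}R_{i+2})$, so only $o(V)$ pairs are lost.

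By \eqref{covol}, the lattice of a skew pair contains a vector $u\ne0$ with
$|u|_Z\ll B^{1+\eta}/U$. Suppose that no $u_i$ is zero. Then $w=\pi(u,r,s)$ is an
integral point of $C$ whose coordinates are $O(B^{2+\eta}/U)$. By the divisor bound
each $w$ arises from $B^{o(1)}$ pairs. So Corollary \ref{upper}(2) bounds the number
of these pairs by
\[
B^{4+2\eta+o(1)}U^{-2}=VB^{1+2\eta+o(1)}U^{-1}\le VB^{-\delta/2+o(1)} .
\]

Suppose instead that $u_1=0$, say. Then $c_2u_2+c_3u_3=0$ with
$c_2c_3u_2u_3\ne0$, so
\[
d:=\gcd(c_2,c_3)\ge\frac{|c_2|}{|u_3|}
\gg\frac{B^{1-\eta}}{U_2}\cdot\frac{U}{B^{1+\eta}U_3}=U_1B^{-2\eta}\ge B^{\delta/2}.
\]
Fix $r_1,s_1,r_3,s_3$. This fixes $c_2\ne0$, which leaves $B^{o(1)}$ choices for $d$.
Since $\gcd(r_1,s_1)\mid\Delta$, the condition $d\mid a_3r_2s_1-b_3r_1s_2$ puts
$(r_2,s_2)$ in a sublattice of $\Z^2$ of index $\gg d$. A triangular basis shows that
this sublattice has $O(R_2S_2/d+R_2+S_2)$ points in the relevant box. So these pairs
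also number at most $VB^{-\delta/2+o(1)}$.
\end{proof}

\begin{proposition}\label{onebox}
$N(Z)/B^2\to\mathfrak S\int_{\Phi=0}f\,|\omega'|_\infty$ as $B\to\infty$.
\end{proposition}
\begin{proof}
By Lemma \ref{lattice}(3), each $(r,s)\in\mathcal A$ contributes $O(U/B)$ to $N(Z)$.
So the skew pairs contribute $o(UV/B)=o(B^2)$. Let $\mathcal A'$ be the set of the
other pairs.

Fix $P$ so large that $p\nmid\Delta$ and $\Omega'_p=\Omega_p$ for all $p>P$. Let
$N_P$ be the sum of $f(z/Z)$ over the integral zeros of $\Phi$ with
$(r,s)\in\mathcal A'$ and $z\in\Omega'_p$ for all $p\le P$. We show first that
\begin{equation}\label{tail}
N(Z)=N_P+O(B^2/P)+o(B^2),
\end{equation}
with an implied constant independent of $P$. By Lemma \ref{omega}(3), a point counted
by $N_P$ lies outside $\Omega'$ only if, for some $p>P$, either $p\mid u$ or
$p\mid\gcd(u_i,r_is_i)$ for some $i$.

For a given pair in $\mathcal A'$, Lemma \ref{lattice}(2) shows that the vectors $u$ of
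the first kind number
\[
\ll\sum_{P<p\ll B}\Big(\frac1{p\lambda_1}+\frac1{p^2\lambda_1\lambda_2}\Big)
\ll\frac UB\Big(B^{-\eta}\log B+\frac1P\Big).
\]
The remaining $u$ are primitive. To count those with $p\mid\gcd(u_1,r_1s_1)$, apply
Lemma \ref{lattice}(3) to $(pc_1,c_2,c_3)$, with $U_1/p$ in place of $U_1$. This does not
change $\mu$, and by Lemma \ref{coeff}(2) it does not change $g$. So in total they number
\[
\ll\sum_{(r,s)\in\mathcal A}\ \sum_{p\mid r_1s_1,\ p>P}\Big(1+\frac U{pB}\Big)
\ll V\log B+\frac{UV}{BP}.
\]
The other two indices are treated alike. As $V\le B^{2-\delta}$, this proves \eqref{tail}.

Next we evaluate $N_P$. Give the plane $c\cdot u=0$ the form $du/d\Phi$. For real
$(r,s)$ let $J(r,s)$ be the integral of $f(u,r,s)$ over this plane. The function $J$ is
continuous of compact support, by Lemma \ref{coeff}(3). For $(r,s)\in\Z_p^6$ let
$J_p(r,s)$ be the measure of the set of $u$ in the $p$--adic plane with
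$(u,r,s)\in\Omega'_p$. The function $J_p$ is supported on the admissible points. It is
locally constant, by Lemma \ref{coeff}(1), and is at most $1$ if $p\nmid\Delta$.

The conditions at the primes $p\le P$ depend only on $z$ modulo a fixed integer $Q$.
For the form $du/d\Phi$, the lattice $\Lambda$ has real covolume $1/g$ and
$\Lambda\otimes\Z_p$ has measure $|g|_p^{-1}$. So the proportion of the cosets of
$Q\Lambda$ in $\Lambda$ that satisfy these conditions is $g^{-1}\prod_{p\le P}J_p(r,s)$.
If $(r,s)\in\mathcal A'$, then $Q\Lambda$ has a fundamental domain of diameter
$O(QB^{-\eta})$ for $|\cdot|_Z$, so the sum of $f$ over each coset is a Riemann sum.
Since $\Phi(z)=B\Phi(z/Z)$, the pair $(r,s)$ contributes
\[
\frac UB\Big(J(r/R,s/S)\prod_{p\le P}J_p(r,s)+o(1)\Big)
\]
to $N_P$, uniformly on $\mathcal A'$.

The product of the $J_p$ is bounded independently of $P$. Extend the sum of the main
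term from $\mathcal A'$ to $\Z^6$. The new non--zero terms come from skew pairs, of which
there are $o(V)$, and from pairs with two coordinates divisible by one prime $p>P$, of
which there are $O(V/P)$. All the $R_i$ and $S_i$ tend to infinity, so the extended sum
is again a Riemann sum on each residue class. Hence
\[
N_P=\frac{UV}B\Big(\int J\cdot\prod_{p\le P}\int J_p+O(1/P)+o(1)\Big).
\]
By Fubini's theorem and Lemma \ref{measure}(2), $\int J=\int f|\omega'|_\infty$ and
$\int J_p=(1-1/p)^4\sigma_p(G_p)$. Now let $B$, and then $P$, tend to infinity.
\end{proof}

\section{The asymptotic formula}

Let $\mathcal C$ be the set of integral points of $C$ that lie in every $G_p$.

\begin{proposition}\label{smooth}
If $W\ge0$ is continuous of compact support on $(\R^*)^6$, then
\[
\sum_{w\in\mathcal C}W(w/B)=
\Big(\frac{\mathfrak S}8\int_{C(\R)}W|\omega|_\infty+o(1)\Big)B^2(\log B)^4 .
\]
\end{proposition}
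\begin{proof}
Choose a continuous $\psi\ge0$ of compact support on $(\R^*)^4$, even in each
variable, with integral $1$ for the measure $\prod d\zeta_i/|\zeta_i|$. Put
\[
f(z)=W(\pi(z))\,\psi(z_{11},z_{12},z_{21},z_{22}).
\]
By \eqref{split}, $f$ has compact support, and by Lemma \ref{measure}(1),
$\int f|\omega'|_\infty=\int W|\omega|_\infty$.

Let $t$ run over all real matrices whose rows and columns have sum $1$, with the measure
$dt=\prod_{i,j\le2}dt_{ij}$, and write $B^t=(B^{t_{ij}})$. For $z\in(\R^*)^9$,
\[
(\log B)^4\int f(z/B^t)\,dt=\tfrac1{16}W(\pi(z)/B).
\]
Each $w\in\mathcal C$ has $16$ preimages in $\Omega'$, so
\begin{equation}\label{unfold}
\frac1{B^2(\log B)^4}\sum_{w\in\mathcal C}W(w/B)=\int\frac{N(B^t)}{B^2}\,dt .
\end{equation}

Let $\mathcal P$ be the polytope where all $t_{ij}\ge0$. The integrand vanishes unless
all $t_{ij}\ge-O(1/\log B)$. So its support lies in a fixed bounded set, and it tends to
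zero outside $\mathcal P$. The sums of $t$ along the three even transversals add up
to $3$, so off a null set one of them exceeds $1$. By Proposition \ref{onebox} the
integrand therefore tends to $\mathfrak S\int W|\omega|_\infty$ almost everywhere
on $\mathcal P$.

Split the integrand into the contributions of the special and the non--special points.
The first tends to zero in $L^1$, by Lemma \ref{special} and the analogue of
\eqref{unfold} for those points. The second therefore converges in measure to the limit
just found. It is bounded uniformly in $t$ and $B$, by Proposition \ref{box}, since the
integral points in the support of $f(\cdot/B^t)$ lie in $O(1)$ dyadic boxes with
$M\ll B$. So we can pass to the limit in \eqref{unfold}.

Finally, by MacMahon's formula $n\mathcal P$ contains $\binom{n+2}2+3\binom{n+3}4$
integer matrices, so that $\mathcal P$ has volume $1/8$.
\end{proof}

\begin{theorem}\label{main}
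Suppose that $G_\infty\subset\R^6$ is bounded and that its boundary meets $C(\R)$ in a
null set. Then
\[
\#(\mathcal C\cap BG_\infty)=
\Big(\frac18\,\sigma_\infty(G_\infty)\prod_p\Big(1-\frac1p\Big)^4\sigma_p(G_p)+o(1)\Big)
B^2(\log B)^4 .
\]
\end{theorem}
\begin{proof}
For the part of $G_\infty$ where $\min|w_i|>\epsilon$, this follows from Proposition
\ref{smooth} by approximating the characteristic function from above and below.
Corollary \ref{upper}(1) bounds the rest, and we let $\epsilon\to0$. That corollary,
together with Proposition \ref{smooth} for unrestricted $G_p$, also shows that
$\sigma_\infty(G_\infty)$ is finite.
\end{proof}

\section{Computing Peyre's constant}

Fix any norm on $\R^6$, and define the height of a point of $X(\Q)$ to be the norm of a
primitive integral vector representing it. Write $\sigma_\infty$ for the measure
$\sigma_\infty(G_\infty)$ of the unit ball.

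Blowing up the planes in turn gives a projective small resolution $\tX\to X$ over $\Q$.
We have $-K_{\tX}=2H$, where $H$ is the hyperplane class, so the square of our height is
anticanonical. By \cite[\S3]{SB}, the geometric Picard group of $\tX$, which is the class
group of $X$, is free of rank $5$ and is generated by the $L_{ij}$, the relations being
that all row and column sums agree. The prediction of \cite{FMT,P} for the number of
points of height at most $B$ is thus
\[
\alpha\beta\tau\,B^2(\log B^2)^4 .
\]
Here $\beta=\#H^1(\Q,\Pic\tX_{\overline\Q})$, which is $1$ because the Galois action is
trivial, and
\[
\alpha=\frac1{4!}\int_{\mathrm{Eff}^\vee}e^{K_{\tX}\cdot\gamma}\,d\gamma,\qquad
\tau=\tau_\infty\prod_p(1-1/p)^5\tau_p ,
\]
where $\tau_v$ is the Tamagawa volume of $\tX(\Q_v)$.

\begin{lemma}\label{constant}
\begin{enumerate}
\item[(1)] The effective cone of $\tX$ is generated by the $L_{ij}$.
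\item[(2)] $\alpha=1/256$.
\item[(3)] $\tau_\infty=\sigma_\infty$ and $(1-1/p)\tau_p=\sigma_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The map $\gamma\mapsto(\gamma\cdot L_{ij})$ identifies the dual of $\Pic\tX$ with
the lattice of integer matrices whose rows and columns all have the same sum
$h=\gamma\cdot H$. By Birkhoff's theorem, the dual of the cone spanned by the $L_{ij}$ is
generated by the six permutation matrices. Fix general values for the entries of $z$ off
one transversal, even or odd. The zeros of $\Phi$ then map to a line in $X$ that misses the
nodes and whose class is the corresponding permutation matrix. These lines sweep out $X$,
so every effective divisor is non--negative on each permutation matrix. This gives (1).

(2) The numbers $h$ and $\gamma\cdot L_{ij}$, for $i,j\le2$, are coordinates on the lattice,
and the slice of $\mathrm{Eff}^\vee$ at level $h$ is $h\mathcal P$. So
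\[
\alpha=\frac1{24}\cdot\frac18\int_0^\infty h^4e^{-2h}\,dh=\frac1{256}.
\]

(3) Locally write $w=\lambda w_0$, where $w_0$ is a section of the cone. Then
$\omega=\lambda\,d\lambda\wedge\omega_0$ for a $3$--form $\omega_0$ on $X$, and the
Tamagawa measure is $|\omega_0|_v/\|w_0\|_v^2$. The integral of $|\lambda|\,d\lambda$ over
$\|w\|_\infty\le1$ is $\|w_0\|_\infty^{-2}$, and over $\|w\|_p=1$ it is
$(1-1/p)\|w_0\|_p^{-2}$. The planes and the exceptional curves have measure zero.
\end{proof}

\begin{theorem}\label{manin}
Suppose that $X$ is a split 9--nodal cubic threefold over $\Q$. The number of rational
points of $X-\bigcup L_{ij}$ of height at most $B$ is asymptotic to
$\frac1{16}\tau B^2(\log B)^4$. So the conjecture of Manin and Peyre holds for $X$.
\end{theorem}
\begin{proof}
Each rational point has two primitive representatives. By Theorem \ref{main} the leading
coefficient is therefore $\frac1{16}\sigma_\infty\prod(1-1/p)^4\sigma_p$. By Lemma
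\ref{constant} this is $\tau/16=2^4\alpha\beta\tau$. It is positive, by Lemma
\ref{measure}(3) and because $X$ has smooth rational points.
\end{proof}

\begin{remark}
The computation in Lemma \ref{constant}(3) is local, so Theorem \ref{main} also says that
the rational points are equidistributed for the Tamagawa measure. A rational linear change
of coordinates alters the height only by changing the norm and by a factor that depends on
$w$ modulo a fixed integer. So Theorem \ref{manin} holds for the height in any system of
rational coordinates on $\PP^4$.
\end{remark}

\end{document}
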